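# A rigidity theory for Willmore surfaces of large genus, and Kusner's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for each $c>0$, a closed Willmore surface in $S^3$ of sufficiently large genus $g$ and energy at most $8\pi-c/g$ is a Möbius image of the Lawson surface $\xi_{g,1}$. No symmetry is assumed. Consequently, Kusner's conjecture holds in all sufficiently large genera.

# Part 1. Introduction and Main Theorems

The Willmore energy of a closed surface $\Sigma\subset S^3$ is $W(\Sigma)=\int_\Sigma(1+H^2)$, where $H$ is the average of the principal curvatures. It is Möbius invariant and equals the area when $\Sigma$ is minimal. We first recall what is known about minimising it in a given genus.

Simon [Sim93a] and Bauer–Kuwert [BK03] proved that the infimum $\beta_g$ among closed orientable surfaces of genus $g$ is attained by a smooth Willmore surface. Marques–Neves [MN14] proved that for $g=1$ the minimiser is the Clifford torus. In 1989, Kusner [Kus89] conjectured that in every genus it is Lawson's minimal surface $\xi_{g,1}$ [Law70]. For large genus, Kuwert–Li–Schätzle [KLS10] showed that $\beta_g\to8\pi$, and Heller–Heller–Traizet [HHT23] showed that
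$$W(\xi_{g,1})=8\pi-\frac{4\pi\log2+o(1)}{g}.\tag{0.1}$$

Kusner–Lü–Wang [KLW] studied the conjecture among surfaces with large symmetry groups, and Kusner–Wang [KuW26] proved that $\xi_{g,1}$ is a local minimiser. To our knowledge, the conjecture was not known for any $g\ge2$. For minimal surfaces, Kapouleas [Kap11] raised the related question of the uniqueness of desingularisations of two great spheres, and Kapouleas–Wiygul [KW20] proved that $\xi_{g,1}$ is isolated.

Our main theorem is the following.

**Theorem A.** *For every $c>0$ there is $g_0$ such that every closed Willmore surface in $S^3$ of genus $g\ge g_0$ with $W\le8\pi-c/g$ is a Möbius image of $\xi_{g,1}$.*

*In particular, for all sufficiently large $g$, every closed orientable immersed surface of genus $g$ satisfies $W\ge W(\xi_{g,1})$, with equality only for Möbius images of $\xi_{g,1}$.*

**Remark.** The bound $8\pi-c/g$ cannot be replaced by $8\pi$, because of the minimal doublings of the equator in [KKMS24]. Our $g_0$ is not effective, and small genera remain open.

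As $g\to\infty$ our surfaces approach a pair of spheres, yet they have no point of density two. In the language of Minter–Xiao [MX26], the whole surface is a *density gap*, so Simon's theory of cylindrical cones [Sim93b] does not apply. We use their strategy for overcoming this, which has two parts.

1. Gaps are described by a lower-density theorem, applied at the scale of the gap. For us this is Bi's recent classification (Theorem 1.1).
2. Cones are ordered from coarse to fine, here as double planes and then pairs of distinct planes. As in [Wic14], one linearises at the finer cone only when its excess is much smaller than that of the coarser one. This makes our estimates uniform in the angle between the planes.

Our surfaces are neither stable nor, a priori, minimal, so we quote no theorem from [MX26]. We also borrow from [Bi26] the use of weak $(1,1)$ estimates at small angles and of a conservation law along the axis.

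## 1. Preliminaries and Reductions

Call $\Sigma$ *balanced* if it has the largest area among its Möbius images. The first variation then gives $\int H\nu=0$, where $\nu\in\mathbb R^4$ is the unit normal. There are three ingredients in the proof of Theorem A.

**Theorem B.** *Let $\Sigma_k$ be closed Willmore surfaces of genus $g_k\to\infty$ with $W(\Sigma_k)=8\pi-\delta_k<8\pi$. After Möbius transformations, a subsequence is balanced and converges as varifolds to a sum of two great spheres. If these coincide, then $g_k\delta_k\to0$.*

**Theorem C.** *If the two spheres in Theorem B are distinct, then $\Sigma_k$ is minimal for large $k$.*

**Theorem D.** *In that case, $\Sigma_k$ is congruent to $\xi_{g_k,1}$ for large $k$.*

*Proof of Theorem A.* A sequence of counterexamples has $g_k\delta_k\ge c$, which contradicts Theorems B–D. By (0.1), the first assertion applies to minimisers. ∎

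### 1.1. Notation and set-up

We work along sequences, omit the index, and pass to subsequences freely. Constants do not depend on the index, and $f\approx f'$ means that the ratio is bounded above and below. Estimates proved along every sequence hold uniformly.

Throughout, $\Sigma$ is a closed Willmore surface with $W<8\pi$, or a stereographic image of one. It is connected and embedded [LY82]. The Willmore equation is $LH=0$, where $L=\Delta+|A^\circ|^2$, and the kernel of $L$ is Möbius invariant. By elliptic regularity, a bound on $|A|$ gives interior bounds on all its derivatives.

In $\mathbb R^3$ our signs are $\Delta x=2H\nu$ and $\Delta\nu=-|A|^2\nu-2\nabla H$. Simon's monotonicity formula [Sim93a] says that
$$\Theta(r)=r^{-2}\!\int_{B_r}\!(1+Hx\cdot\nu)+\tfrac14\!\int_{B_r}\!H^2\quad\text{obeys}\quad d\Theta=\Big(\frac H2+\frac{x\cdot\nu}{|x|^2}\Big)^2dA,\quad\Theta(\infty)=\frac W4.\tag{1.1}$$

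Let $\chi$ be a cut-off function at scale $R$, and let $\psi=X\cdot\nu$. Here $X$ is either a constant unit vector, or $X=(x-y)/R$ with $|X|\approx1$ on $\operatorname{spt}\chi$. Test the equation for $\psi$ with $\chi^2\psi$ and use $|A^\circ X^\top|^2=\frac12|A^\circ|^2|X^\top|^2$. This gives
$$\int\chi^2|A|^2\le C\int_{\operatorname{spt}\chi}\big((|A|^2+R^{-2})\psi^2+H^2\big).\tag{1.2}$$

A point $q$ is a *neck*, of *radius* $\rho(q)=|A(q)|^{-1}\le1$, if $|A|\le2|A(q)|$ on $B_{\rho(q)}(q)$. By point-picking, if $|A(x)|\ge C/r$ and $r\le 1$, then $B_r(x)$ contains a neck of radius at most $|A(x)|^{-1}$.

The Scherk surface $\mathsf S_\alpha$ is
$$\cos^2\!\alpha\,\cosh(x_1/\cos\alpha)-\sin^2\!\alpha\,\cosh(x_2/\sin\alpha)=\cos x_3 .$$
In polar coordinates $(r,\vartheta)$ about the $x_3$-axis, its wing in the first quadrant satisfies
$$r\sin(\vartheta-\alpha)=d(\alpha)+O(e^{-r}),\qquad d(\alpha)=-\sin2\alpha\,\log\tan\alpha.\tag{1.3}$$

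**Theorem 1.1** ([Bi26, Theorem 1.1]). *A connected, properly embedded minimal surface in $\mathbb R^3$ with density two at infinity is a catenoid or a singly periodic Scherk surface.*

**Lemma 1.2.** *Suppose $\int H^2\to0$ locally in an open set $O\subset\mathbb R^3$. Then $\Sigma$ converges in $O$ to a stationary integral varifold, also locally in Hausdorff distance, and smoothly near points of density one.*

*If $O=\mathbb R^3$, the limit is a sum of at most two planes, a catenoid or a Scherk surface. If $O$ is an annulus about $0$ and the limit is conical, it is a sum of at most two planes.*

*Proof.* Convergence follows from (1.1) and Allard's compactness theorem. Also by (1.1), density ratios in the limit are at most two, and so is the density of a conical limit. Suppose the curvature were unbounded near a point of density one. Rescaling at necks would give a complete non-flat minimal surface with density ratios one, which is impossible.

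We now follow [Bi26, Lemma 2.2]. A tangent cone which splits a line consists of at most four half-planes. Three is impossible, since a circle would cross the closed surface $\Sigma$ three times. Four balanced half-planes form two planes. Hence every cone which arises is a sum of planes. A limit in $\mathbb R^3$ with a point of density two is a cone. Otherwise it is smooth and embedded, and Theorem 1.1 applies. ∎

**Lemma 1.3.** *If $g\to\infty$, then $\Sigma$ has a balanced Möbius image, whose area tends to $8\pi$.*

*Proof.* Along divergent Möbius transformations the area has upper limit at most $4\pi$. So it suffices to rule out that all images have area at most $8\pi-\eta$.

In that case no catenoid or Scherk surface arises in Lemma 1.2, as we could blow it down. So there is $\varepsilon>0$ such that $|A(x)|\le C/r(x)$ on a compact stereographic image, where $\int_{B_{r(x)}(x)}H^2=\varepsilon$.

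Select disjoint balls $B_{r(y_j)}(y_j)$ greedily, smallest first. There are at most $8\pi/\varepsilon$ of them, and $r(x)\ge c\min_j(|x-y_j|+r(y_j))$. Summing (1.2) over a Whitney cover gives
$$\int|A|^2\le C+C\sum_j\int\frac{((x-y_j)\cdot\nu)^2}{|x-y_j|^4}.$$
This is bounded by (1.1), contradicting Gauss–Bonnet. ∎

### 1.2. Overview of the proof

In Part 2 we show that the density deficit about a neck decays like the inverse of the radius, and faster if the angle is small. This proves Theorem B. In Part 3 we show that $\Sigma$ is a chain of comparable Scherk necks. A blow-up analysis of the linear equation $LH=0$ then gives $H=0$. Finally, we find two reflection symmetries and compare $\Sigma$ with a Lawson surface.

# Part 2. The Main Decay Estimates

## 2. Statements

Let $\Sigma$ be balanced. Put $\delta=8\pi-W$ and $\delta_0=8\pi-|\Sigma|=\delta+\int H^2$, so that $\delta_0\to0$. Fix $q\in\Sigma$ and project stereographically from $-q$, sending $q$ to $0$ and the equator to the unit sphere.

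In this Part, $H$ and $\nu$ are Euclidean. Put $t=\log|x|$, $d\mu=|x|^{-2}dA$ and $\nu_*=x\cdot\nu/|x|$. The functions
$$H_-=|x|H,\qquad H_0=H_-+(1+\tanh t)\nu_*,\qquad H_+=H_-+2\nu_*$$
are the normalised Euclidean, spherical and inverted mean curvatures. In particular $\int H_0^2\,d\mu\le\delta_0$.

The *deficit* is $\mathfrak d(t)=4\pi-e^{-t}\int_{\{|x|=e^t\}}|\nabla|x||$. By (1.1),
$$\mathfrak d(t)=\frac\delta2+\frac12\int_{>t}H_+^2\,d\mu+\frac12\int_{<t}H_-^2\,d\mu,\qquad d\mathfrak d=-2\nu_*(H_-+\nu_*)\,d\mu.\tag{2.1}$$
Define
$$D(t)=\int_{|\log|x|-t|<2}(H_-^2+\nu_*^2)\,d\mu,\quad V(t)=\delta_0+\int_{>t}H_+^2\,d\mu,\quad U(t)=\sup_{l\ge0}e^{-3l/2}V(t-l).$$
Then $U$ is bounded and non-increasing, $U(t-l)\le e^{3l/2}U(t)$, and $V\le\delta_0+2\mathfrak d$. Since $H_+-H_0=(1-\tanh t)\nu_*$, for $t\le0$ we have
$$D(t)+\mathfrak d(t)\le CU(t),\quad\int_{<t}\!H_-^2\,d\mu\le C\delta_0+Ce^{4t}U(t),\quad\int_{>0}\!e^{-4t}\nu_*^2\,d\mu\le CU(0).\tag{2.2}$$
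Dilating the chart by $e^{-s}$ replaces $\tanh t$ by $\tanh(t-s)$ in $H_0$, and cannot increase the spherical area. Hence
$$\delta_0\le4\mathfrak d(s)+8\int e^{-4|t-s|}\nu_*^2\,d\mu\qquad\text{for all }s.\tag{2.3}$$

A *pair* $\mathbf C$ consists of two planes through $0$, possibly equal, with normals $n_1,n_2$. In adapted coordinates they are $x_2=\pm ax_1$, with $0\le a\le3/2$. Put $\zeta=\operatorname{dist}(\nu,\{\pm n_1,\pm n_2\})$. On $\Sigma_t=\Sigma\cap\{|\log|x|-t|<1\}$ define the two-sided excess
$$E_{\mathbf C}(t)^2=\int_{\Sigma_t}\zeta^2\,d\mu+\sum_{j=1}^2\ \inf_{S\subset\Sigma_t,\ \mu(S)=1}\int_S|\nu\wedge n_j|^2\,d\mu .$$
The second term ensures that $\operatorname{dist}(\mathbf C,\mathbf C')\le C(E_{\mathbf C}(t)+E_{\mathbf C'}(t))$.

Let $E(t)=\min_{\mathbf C}\sum_{|j|\le1}E_{\mathbf C}(t+j)$, attained by $\mathbf C_t$ with slope $a(t)\le1$. Finally, define the quadratic form $\mathcal N(v)=\int_\Sigma(\nu\cdot v)^2$ on $\mathbb R^4$, computed in $S^3$.

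**Theorem 2.1.** *Let $q$ be a neck with $\rho(q)\to0$, and let $a=a(0)$.*

1. *If $a\to0$, then $U(0)=o(\rho(q))$.*
2. *If $a\to\tan\alpha>0$, the rescalings at $q$ converge to a Scherk surface with wings parallel to $\lim\mathbf C_0$. Moreover $\mathcal N(q)\approx\rho(q)$, and $U(t)\approx\rho(q)e^{-t}$ for $\log\rho(q)\le t\le0$.*

## 3. The Blow-Up Class

Use coordinates adapted to $\mathbf C$, and let $\pi(x)=z=(x_1,x_3)$. Over a planar domain $\Omega$ we consider the part of $\Sigma$ near the planes. We also consider its rescalings over small discs $\mathbb D_r(y)$, where the sheets may be far apart.

Put $h^2=\int H^2$. Throughout this section,
$$h\to0,\qquad\int\zeta^2\to0,\qquad\pi_\#(|\nu_2|\,dA)\rightharpoonup2\,dz.$$
Conclusions hold on compact subsets of $\Omega$. The first lemma is a version of Almgren's Lipschitz approximation.

**Lemma 3.1.** *There are uniformly Lipschitz functions $u_1\le u_2$ and a set $\mathcal G$ over which $\Sigma$ is the union of their graphs, with slopes at most $2$. Both $|\mathcal G^c|$ and the area over $\mathcal G^c$ are at most $C|\{\zeta>\eta_0\}|$, for a fixed $\eta_0>0$.*

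*Proof.* Let $y\in\mathcal G$ if $\{\zeta>\eta_0\}$ has area at most $\eta_0r^2$ over $\mathbb D_r(y)$ for all $r\le r_0$. Suppose $\eta_0$ is small, $y\in\mathcal G$ and $r\ll r_0$. By Lemma 1.2, near any of its points over $\mathbb D_r(y)$, $\Sigma$ is close at scale $r$ to one or two planes parallel to those of $\mathbf C$.

Thus $\Sigma$ falls into vertically separated clusters of diameter at most $Cr$. In each cluster, a smoothed mean of the number of sheets is close to $1$ or $2$. The total mean is continuous in $r$ and initially close to $2$, so it stays close to $2$. In the same way, each cluster has as many points over $y$ as it has planes.

Taking $r=2|y-y'|$ gives the Lipschitz bound on $\mathcal G$, and we extend. For the last assertion, cover $\mathcal G^c$ by maximal discs violating the condition. The area over each is at most $Cr^2$. ∎

Testing the first variation with functions of $z$ gives
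$$\operatorname{div}\sum_iT(\nabla u_i)=O(|H||\nu\wedge e_2|),\qquad\operatorname{div}\sum_i\frac{\nabla u_i}{\sqrt{1+|\nabla u_i|^2}}=O(|H|),\tag{3.1}$$
where $T(p)=((1+|p|^2)I-p\otimes p)/\sqrt{1+|p|^2}$. The right sides are pushed forward from $\Sigma$. Both equations hold up to the divergence of a measure bounded by $dz+\pi_\#dA$ on $\mathcal G^c$.

### 3.1. Coarse blow-ups

**Lemma 3.2.** *Suppose $a=0$, $\int\zeta^2=O(\varepsilon^2)$ and $h=o(\varepsilon)$, where $\varepsilon\to0$. Put $p_i=\nabla u_i/\varepsilon\in\mathbb C$.*

1. *$|\{\zeta\ge\eta\}|=o(\varepsilon^2)$ for every $\eta>0$.*
2. *The unordered pair $\{p_1,p_2\}$ converges in measure to $m\pm\sqrt s$, with $m,s$ antiholomorphic.*
3. *If $e\cdot p_i$ converges in $L^2$ for a continuous unit vector field $e$, then the convergence in (2) is in $L^2$.*
4. *If $\int x_2^2=O(\varepsilon^2)$, then $u_i/\varepsilon$ converges in $L^2$ to a locally Lipschitz function $\hat u_i$, and $|p_1|^2+|p_2|^2\rightharpoonup\frac12\Delta(\hat u_1^2+\hat u_2^2)$.*

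*Proof.* (1) Fix $\lambda>0$. By Vitali's lemma, it suffices to find about each point of $\{\zeta\ge\eta\}$ a small ball with $|\{\zeta\ge\eta\}\cap B_{5R}|\le\lambda\int_{B_R}\zeta^2$.

Rescale by the largest $r$ with $\int_{B_r}\zeta^2=\eta'r^2$, where $\eta'\ll\eta^2$, and apply Lemma 1.2. The limit has $\int_{B_1}\zeta^2>0$, and its asymptotic planes have $\zeta<\eta/2$. There are three cases.

- For planes, $\{\zeta\ge\eta\}$ is empty.
- For a catenoid, this set is bounded, while $\int\zeta^2=\infty$.
- For a Scherk surface, its area grows linearly, while $\int_{B_R}\zeta^2$ grows quadratically.

In each case a suitable $R$ exists.

(2) We have $T(p)=I+\frac12|p|^2I-p\otimes p+O(|p|^4)$. By (1) and (3.1), both $p_1+p_2$ and $p_1^2+p_2^2$ satisfy $\partial f=\operatorname{div}R+R_0$, where the measures $R,R_0$ tend to zero in mass. By the weak $(1,1)$ Calderón–Zygmund estimate, both converge to antiholomorphic functions, in measure and in distributions.

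(3) We have $\sum|p_i|^2=2\sum(e\cdot p_i)^2-\operatorname{Re}(\bar e^2\sum p_i^2)$. So this non-negative function has the same limit in measure and in distributions. It therefore converges in $L^1$.

(4) By (2), weak limits of $p_i$ are bounded by $|m|+|s|^{1/2}$. The identity follows by testing the first variation with $\phi(z)x_2e_2$ and using (1). ∎

### 3.2. Fine blow-ups

Now let $a>0$. Let $\mathcal G_0$ be the set over which $\Sigma$ has exactly two points, with slopes at most $2$. There we write the two gradients as $P\pm((a,0)+Q)$, with $|Q|$ as small as possible. Elsewhere we set $P=Q=0$.

Let $\mathsf Z$ be the measure equal to $(|P|^2+|Q|^2)\,dz$ on $\mathcal G_0$, and to $dz+\pi_\#dA$ off $\mathcal G_0$. Put $S_\eta=\mathcal G_0^c\cup\{|P|+|Q|>\eta a\}$. The fine regime is
$$E_{\mathbf C}+h=o(a).\tag{$\dagger$}$$

**Lemma 3.3.** *Suppose $(\dagger)$ holds and $\Sigma$ is close to $\mathbf C$ over an annulus $\Omega$ about $0$. Let $\Omega'\Subset\Omega''\Subset\Omega$. Then:*

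*(a) $\mathsf Z(\Omega')\le C(\int\zeta^2+h^2)$;*

*(b) for all $\eta,\lambda>0$, eventually $\mathsf Z(S_\eta\cap\Omega')\le\lambda\mathsf Z(\Omega'')+C_{\eta,\lambda}(\int(x\cdot\nu)^2+h^2)$.*

*Proof.* First, $\mathsf Z=o(a^2)$ locally. If $a\not\to0$, this follows from smooth convergence off the axis. If $a\to0$, apply Lemma 3.2 with $\varepsilon=a$ and $e=(0,1)$, noting that $|\nu_3|\le\zeta$. The limit pair takes values in $\{\pm1\}$, so it is constant. Both values occur, by the definition of $E_{\mathbf C}$.

Fix $\eta'\ll\eta$. For $\mathsf Z$-almost every $y\in S_\eta$ there is a largest $r$ with $\mathsf Z(\overline{\mathbb D}_r(y))\ge(\eta'ar)^2$, and $r\to0$ uniformly. Let $\psi=\zeta$ in (a) and $\psi=x\cdot\nu$ in (b). Suppose that
$$r^{-2}\int\psi^2+\int H^2=o(a^2)\quad\text{over }\mathbb D_{10r}(y),\tag{3.2}$$
and rescale so that $r=1$. We claim that on $\mathbb D_5$ we have $\mathsf Z(\mathcal G_0^c)=o(a^2)$, and that $(P,Q)/a$ converges in $L^2$ to a function bounded by $C\eta'$. In case (a) this function is zero.

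If $a\not\to0$, the limit of each cluster is tangent to a fixed direction, so it consists of planes. By the maximality of $r$ there are exactly two, with gradients within $C\eta'a$ of $\pm(a,0)$. Convergence is smooth off their intersection, and the claim follows.

If $a\to0$, we use Lemma 3.2(3). In case (a) we take $e=(0,1)$. In case (b) we take $e=y/|y|$ and use
$$z\cdot\nabla u_i-u_i=O(|x\cdot\nu|)\quad\text{on }\mathcal G,\tag{3.3}$$
in the original coordinates. Together with the Poincaré inequality, this shows that $e\cdot\nabla u_i/a$ tends to a constant. The claim then follows from the mean value property of $m$ and $s$.

In case (a), the claim contradicts the choice of $r$. In case (b), it gives $\mathsf Z(S_\eta\cap\mathbb D_{5r})\le\lambda\mathsf Z(\overline{\mathbb D}_r)$. If instead the left side of (3.2) is at least $ca^2$, then $\mathsf Z(\mathbb D_{50r})\le C\int_{\mathbb D_{10r}}(\psi^2+H^2)$.

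Vitali's lemma now proves (b), and bounds $\mathsf Z(S_{1/10}\cap\Omega')$ as in (a). Off $S_{1/10}$ we have $\mathsf Z\le C\pi_\#(\zeta^2dA)$. ∎

Let $\mathcal Pf=(\partial_1f_1/(1+a^2)+\partial_3f_3,\ \partial_3f_1-\partial_1f_3)$. After stretching one coordinate, this is the Cauchy–Riemann operator.

**Lemma 3.4.** *Let $\mathcal E^2=\mathsf Z(\Omega)$. Then $(P,Q)=(\hat P,\hat Q)+R_1+R_2$, where $\mathcal P\hat P=\mathcal P\hat Q=0$ and*
$$\|R_1\|_{L^{1,\infty}}\le C(\mathcal E^2+h^2)/a,\qquad\|R_2\|_{L^2}\le Ch.$$
*The constant depends polynomially on the size of $\Omega$ and on the inverse distance to $\partial\Omega$.*

*Proof.* Since $T$ is even, the first sum in (3.1) equals $2T(a,0)+2T'(a,0)Q+O(\mathsf Z)$. A direct computation gives $\operatorname{div}(T'(a,0)Q)=a(1+a^2)^{-1/2}(-(\mathcal PQ)_1,(\mathcal PQ)_2)$. Also $|\nu\wedge e_2|\le C(a+\zeta)$.

The second equation in (3.1) gives the first component of $\mathcal PP$. The second component comes from $2P=\nabla(u_1+u_2)$ on $\mathcal G$.

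Thus $\mathcal PP$ and $\mathcal PQ$ have the form $\operatorname{div}R+R_0+R'$. Here $R,R_0$ have mass at most $C(\mathcal E^2+h^2)/a$, and $\|R'\|_{L^2}\le Ch$. Convolve these terms with the fundamental solution. ∎

## 4. Proof of the Main Estimates

### 4.1. Bounding the excess

The following is Simon's identity [Sim93b, Section 3]. Write $x^\flat=(x_1,x_2,0)$ and $r=|x^\flat|$. Over a fixed annulus, let $X$ be the sum of $\int_\Sigma((x^\flat\cdot\nu)^2+r^2\zeta^2)$ and the integrals of $r^2$ over the parts of $\Sigma$ and of the graphs of $u_i$ lying over $\mathcal G^c$. Below, $D$ and $E_{\mathbf C}$ are taken on a slightly larger annulus.

**Lemma 4.1.** *Let $\Sigma$ be close to $\mathbf C$, and let $\psi=\psi(t)$ be smooth and supported in $(-1,1)$. Then*
$$\Big|\int\psi\,\mathfrak d\,dt-2\int\psi\,\nu_*^2\,d\mu\Big|\le CX+CX^{1/2}(D^{1/2}+E_{\mathbf C}).$$
*Moreover $X\le C(D+E_{\mathbf C}^2)$.*

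*Proof.* Put $\Psi(|x|)=|x|^{-2}\psi$ and $G=\Psi'r^2/|x|$, a function of $(r,x_3)$. The first variation along $\Psi x^\flat$ gives
$$\int\Psi(1+\nu_3^2)=-\int G+O(X^{1/2}D^{1/2}).$$
On $\mathbf C$ the same identity reads $4\pi\int\psi\,dt=-4\iint_{r>0}G\,dr\,dx_3$.

Let $u=u_i$, with area element $J$. On its graph, $J^2-(\partial_1r)^2=r^{-2}(u-x_1\partial_1u)^2+(\partial_3u)^2$. Wherever $x_1\partial_1r<0$, we have $r\le C|u-x_1\partial_1u|$. So up to $O(X)$ we may replace $J$ by $\operatorname{sgn}(x_1)\partial_1r$ in $\int GJ\,dz$.

Integrating in $x_1$ then gives $2\iint_{r>0}G$, with error $C\int|u(0,x_3)|^3dx_3$. Since $u$ is Lipschitz, this error is at most $C\int\operatorname{dist}^2(x,\mathbf C)$ over the graph. That is $O(X)$, because $\operatorname{dist}(x,\mathbf C)\le|x^\flat\cdot\nu|+r\zeta$.

The identity $x\cdot\nu=x_3\nu_3+x^\flat\cdot\nu$ lets us replace $\nu_3^2$ by $\nu_*^2$, and also gives the bound on $X$. Finally, the coarea formula gives $\int\psi(1-\nu_*^2)\,d\mu=\int\psi(4\pi-\mathfrak d)\,dt$. ∎

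**Proposition 4.2.** *If $\mathfrak d(t)\le\pi$, then $E(t)^2+\mathfrak d(t)\le C\sup_se^{-5|s-t|}D(s)$.*

*Proof.* By Lemma 4.1 and (2.1), it suffices to bound $E$. Suppose the bound fails along a sequence. Let $I$ be the largest interval about $t$ on which $D$ is below a small constant. By Lemma 1.2 and continuity, $\mathfrak d$ is small on $I$.

Rescale at a point which nearly maximises $e^{-5|s-t|}E(s)^2$ over $I$. Write $\varepsilon$ for the excess there and $\mathbf C$ for the optimal pair. Then $\varepsilon\to0$, and on every fixed annulus $E_{\mathbf C}=O(\varepsilon)$ and $D=o(\varepsilon^2)$. We obtain a contradiction by finding a pair with excess $o(\varepsilon)$.

*Case 1: $a=O(\varepsilon)$.* Apply Lemma 3.2 on the punctured plane. Part (4) applies because
$$|x_2|\le C(|x\cdot\nu|+|x||\nu\wedge e_2|).\tag{4.1}$$
By (3.3), the $\hat u_i$ are homogeneous of degree one and $z\cdot p_i$ converges in $L^2$. Hence $m=\frac12\nabla(\hat u_1+\hat u_2)$ and $|m|^2+|s|=\frac14\Delta\sum\hat u_i^2$ are homogeneous of degree zero. So $m$ and $s$ are constant. The pair with gradients $\varepsilon(m\pm\sqrt s)$ has excess $o(\varepsilon)$.

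*Case 2: $\varepsilon=o(a)$.* By Lemma 3.3, $\mathsf Z=O(\varepsilon^2)$ and $\mathsf Z(S_\eta)=o(\varepsilon^2)$ for each $\eta$. In Lemma 3.4 we have $(\hat P,\hat Q)=O(\varepsilon)$. Off $S_\eta$ we therefore have $|R_1|\le2\eta a+|R_2|$, so
$$\int_{S_\eta^c}|R_1|^2\le C\eta a\|R_1\|_{L^{1,\infty}}+Ch^2\le C\eta\varepsilon^2+o(\varepsilon^2).$$
Thus $(P,Q)/\varepsilon$ converges in $L^2$ to a solution $(P_\infty,Q_\infty)$ of $\mathcal P=0$. By (3.3), $P_\infty$ is the gradient of a function homogeneous of degree one, so it is constant.

Put $v=(u_2-u_1)/2\ge0$, so that $\nabla v=\pm((a,0)+Q)$ on $\mathcal G$. On compact subsets of $\{x_1>0\}$, (3.3) shows that the negative sign forces $a\le C(|Q|+|x\cdot\nu|)$. This happens on a set of measure $o(\varepsilon^2/a^2)$.

Hence $(v-ax_1)/\varepsilon$ converges in $H^1$ to a homogeneous function of degree one with gradient $Q_\infty$. So $Q_\infty$ is constant. The gradients $\varepsilon P_\infty\pm((a,0)+\varepsilon Q_\infty)$ give the required pair. ∎

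### 4.2. Initial and coarse decay

**Lemma 4.3.** *There are $\varepsilon_*,\Lambda>0$ such that $U(t-\Lambda)\ge2U(t)$ whenever $t\le0$ and $U(t)\le\varepsilon_*$.*

*Proof.* Suppose $U(t-\Lambda)<2U(t)$. The definition of $U$ gives $V(t-3)\ge U(t)$, and we also have $\int_{t-\Lambda}^tD\le CU(t)$.

By Proposition 4.2 and (2.2), the integral over $s\in[t-\Lambda,t-3]$ of the right side of (2.3) is at most $CU(t)$. So for some such $s$,
$$U(t)\le V(s)\le\delta_0+2\mathfrak d(s)\le CU(t)/\Lambda.$$
This is false for large $\Lambda$. ∎

Thus $U$ decays exponentially once it is below $\varepsilon_*$. Write $a=a(0)$. We combine this decay with Proposition 4.2 and (2.2), and sum the distances between consecutive optimal pairs. For some $\gamma>0$, whenever $U(t)\le\varepsilon_*$ and $s,t\le0$, we obtain
$$\begin{gathered}E_{\mathbf C_t}(s)^2\le Ce^{\frac32(t-s)_+}U(t),\qquad|a(t)-a|^2\le CU(t),\\ \delta_0+\int_{<t}H_-^2\,d\mu\le Ce^{\gamma t}U(t).\end{gathered}\tag{4.2}$$

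**Lemma 4.4.** *There are $\varepsilon_1,\Lambda_1>0$ such that if $t\le-\Lambda_1$ and $a^2\le U(t)\le\varepsilon_1$, then $U(t-l)\ge e^{5l/4}U(t)$ for some $l\in[1,\Lambda_1]$.*

*Proof.* Take counterexamples with $\varepsilon^2=U(t)\to0$ and $\Lambda_1\to\infty$, and rescale by $e^t$. By (4.2), Lemma 3.2 applies on the whole plane, including the origin.

By (4.1), the mean of $\hat u_i^2$ over $|z|\approx r$ is $O(r^{1/2})$. Since $\hat u_i$ is Lipschitz, it follows that $|\hat u_i|\le C|z|$ near $0$. By Lemma 3.2(4), for each fixed $l\ge0$ we eventually have $D(t-l)\le C\varepsilon^2$, with $C$ independent of $l$. Hence $V(t-l)\le C(1+l)\varepsilon^2$.

The assumed bound $U(t-l')<e^{5l'/4}\varepsilon^2$ shows that scales below $t-10l$ contribute at most $\varepsilon^2$ to $U(t-l)$. So $U(t-l)\le C(1+l)\varepsilon^2$, contradicting Lemma 4.3. ∎

### 4.3. Graphical representation and fine decay

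Fix a small $\eta>0$, to be chosen in Section 4.4.

**Lemma 4.5.** *Let $\Sigma$ be close to $\mathbf C$ on an annulus, with $E_{\mathbf C}^2+D\le\varepsilon^2$. Suppose $\omega=\varepsilon^2/a^2$ is small, depending on $\eta$, and $\omega\le a^{\eta/2}$. Then on a smaller annulus, $\Sigma$ consists of two smooth graphs over $\{|x_1|\ge\omega^{2/5}\}$.*

*There, the functions $f=u_2-a|x_1|$ and $f=u_1+a|x_1|$ satisfy*
$$|f|\le C\varepsilon\log(C/|x_1|),\qquad|x_1||\nabla f|+x_1^2|\nabla^2f|\le C\varepsilon .$$
*The part of $X$ over $\{|x_1|\le d\}$ is at most $C\varepsilon^2(d^{1/2}+\omega^{1/5})$.*

*Proof.* By Lemma 3.3, $\mathsf Z\le C\varepsilon^2$. Put $v=(u_2-u_1)/2$. Let $|y_1|=d\ge\omega^{2/5}$, and suppose the mean of $v$ over $\mathbb D_{d/C_0}(y)$ is at least $ad/2$, where $C_0$ is large.

Passing from $\mathbb D_r(y)$ to $\mathbb D_{r/2}(y)$ changes the mean by at most $C(ar+\varepsilon)$. Let $r_*=ad/M$, with $M$ large. The hypothesis on $\omega$ gives $\varepsilon\log(M/a)\ll ad$. So $v\ge ad/4=Mr_*/4$ on $\mathbb D_{r_*}(y)$.

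Also $\mathsf Z/r_*^2\le CM^2\omega^{1/5}$ is small. By Lemma 1.2, at scale $r_*$ the surface is smoothly close to two disjoint planes over this disc. So there is no neck over $y$.

Suppose this holds for all $y$ in a disc of radius comparable to $d$. Each sheet is then a Willmore graph with bounded slope. Point-picking and Bernstein's theorem give $|A|\le C/d$, and linear estimates give $|\nabla^2u_i|\le Ca/d$.

A transition of $\nabla u_i$ between $\pm(a,0)$ would cost $ca^2d^2\gg\varepsilon^2$. So $\nabla u_i$ stays near one of these, and linear estimates give the stated derivative bounds.

For fixed small $d$, (3.3) supplies the lower bound on the mean of $v$, the sign of $\nabla v$, and the bound on $|f|$. We now decrease $d$ repeatedly by the factor $1-1/(2C_0)$. At each step the Poincaré inequality supplies the next lower bound on the mean. Continuity preserves the sign, and integrating $\nabla f$ gives the bound on $|f|$.

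It remains to estimate $X$ over $\{|x_1|\le2d_*\}$, where $d_*=\omega^{2/5}\gg\varepsilon$. This strip contains $\mathcal G^c$. Over it we have $r\le Cd_*$, by the Lipschitz bound and the lower density bound. The Poincaré inequality in $x_1$ bounds its contribution by $C(a^2d_*^3+d_*^2\varepsilon^2)\le C\varepsilon^2\omega^{1/5}$. ∎

**Lemma 4.6.** *Suppose $\omega=U(t)/a^2\le a^\eta$ is small and $-t$ is large. Put $K=\min(\omega^{-c},e^{-ct})$, for a small absolute constant $c$. Rescale by $e^t$ and write $U=U(t)$.*

*There is a pair $\mathbf C'$, within $C\sqrt U$ of $\mathbf C_t$, with the following property. On a fixed annulus, at distance at least $C/K$ from the axis, $\Sigma$ is a graph over $\mathbf C'$ of $C^1$ norm at most $C\sqrt UK^{-1/5}$. Moreover, the right side in Lemma 4.1 for $\mathbf C'$ is at most $CUK^{-1/5}$.*

*Proof.* By (4.2), Lemmas 3.3 and 4.5 apply with $\mathbf C_t$ on every dyadic annulus in $\{K^{-1}\le|z|\le K\}$. Apply Lemma 3.4 on this whole region. For small $c$, both errors are at most $K^{-N}\sqrt U$, where $N$ is any prescribed number.

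By (4.2), $(\hat P,\hat Q)$ is $O(K^{3/4}\sqrt U)$ at the inner end and $O(\sqrt U)$ at the outer end. Its Laurent expansion gives constants $P_0,Q_0=O(\sqrt U)$ with
$$|\hat P-P_0|+|\hat Q-Q_0|\le C\sqrt U\big(K^{-1/4}|z|^{-1}+|z|/K\big).$$

On $\{|x_1|\ge|z|/K\}$, Lemma 4.5 shows that $R_1+R_2$ has Lipschitz constant at most $K^C\sqrt U$. For large $N$, interpolation then gives $|R_1+R_2|\le\sqrt U/K$ there.

Let $\mathbf C'$ have gradients $P_0\pm((a(t),0)+Q_0)$. Where $|x_1|\approx|z|\approx1/K$, the height of each wing over $\mathbf C'$ is $O(K^{-1/4}\sqrt U)$. Integrating the gradient bound outwards loses only a factor $\log K$. This proves the first assertion.

Applying Lemma 4.5 with $\mathbf C'$ and $d=C/K$ now gives $X\le CUK^{-2/5}$. ∎

### 4.4. Conclusion

*Proof of Theorem 2.1.* Write $\rho=\rho(q)$. The rescalings at $q$ converge to a catenoid or a Scherk surface. So for $t_0=\log\rho+C_1$, with $C_1$ large, $U(t_0)$ is small but bounded away from zero.

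*The fine range.* Let $[t_1,t_2]$ be an interval on which Lemma 4.6 applies. Fix a smooth $\chi\ge0$ supported in $(-\frac12,\frac12)$ with integral one, and put
$$\tau(t)=\int\chi(s-t)e^s\mathfrak d(s)\,ds .$$
By Lemmas 4.1 and 4.6, together with (2.1) and (4.2),
$$|\tau'(t)|\le Ce^tU(t)K^{-1/5}.$$
By Lemma 4.3, $\int K^{-1/5}dt$ is as small as we like if $\omega(t_1)$ is small and $-t_2$ is a large constant.

Put $\mathfrak m=\sup_{[t_1,t_2]}e^tU(t)$. Since $V\le\delta_0+2\mathfrak d$, we have $\mathfrak m\le C\sup\tau+Ce^{t_1}U(t_1)+Ce^{t_2}\delta_0$. The last term is absorbed using (4.2). Hence
$$\mathfrak m\le Ce^{t_1}U(t_1),\qquad\operatorname{osc}\tau\ll\mathfrak m.\tag{4.3}$$

*Proof of (1).* Let $t_A$ be the last $t\le-\Lambda_1$ with $U(t)\ge a^2$. Lemma 4.4 gives $U(t_A)\le Ce^{-5(t_A-t_0)/4}$, and so
$$e^{t_A}U(t_A)\le C\rho\,U(t_A)^{1/5}.$$
If $t_A=-\Lambda_1$ we are done, since $U(t_A)\to0$.

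Otherwise $U(t_A)=a^2$. By Lemma 4.3, $U$ falls to $a^{2+\eta}$ within a further time $C\eta\log(1/a)+C$. From then on, unless $t_2$ has already been reached, (4.3) applies. So $U(0)\le C\rho\,a^{2/5-C\eta}$, and we fix $\eta$ with $C\eta<1/5$.

*Proof of (2).* By (4.2), the limit at $q$ is asymptotically parallel to $\lim\mathbf C_0$, so it is a Scherk surface. On a Scherk surface, $\mathfrak d(t)=2\int_{>t}\nu_*^2\,d\mu\approx e^{-t}$ for large $t$.

Take $t_1=t_0$. Then $\tau(t_1)\approx e^{t_1}U(t_1)\approx\rho$, uniformly for large $C_1$. So (4.3) gives $\tau\approx\rho$ and $U\approx\rho e^{-t}$.

Finally, $\mathcal N(q)=\int\operatorname{sech}^4\!t\ \nu_*^2\,d\mu$. This is at most $C\rho$ by (2.2). It is at least $c\rho$ by Lemmas 4.1 and 4.6 at $t_2$. ∎

*Proof of Theorem B.* Use Lemma 1.3. By Gauss–Bonnet there are necks with $\rho(q)\to0$. Then $U(0)\to0$ by Lemma 4.3, so by (2.2) and Lemma 1.2 the limit is a sum of two great spheres.

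Suppose these coincide. Cover $S^3$ by finitely many small balls $B$. If $|A|$ is unbounded on $2B$, choose a nearby neck $q$ with $|A|\le1/\rho(q)$ on $2B$. In its chart, (4.2) gives $\int_{B_1}\nu_3^2\le CU(0)$.

Now use (1.2), Theorem 2.1(1) and $U(0)\ge\delta$:
$$\int_B|A|^2\le C+C\rho(q)^{-2}U(0)=C+o(1/U(0))=o(1/\delta).$$
Gauss–Bonnet gives $g\delta\to0$. ∎

# Part 3. The Fine Rigidity Theorem

## 5. Structure Near Two Spheres

From now on the limit spheres are distinct, with half-angle $\alpha\le\pi/4$, and we work in $S^3$. Let $\rho$ be the largest neck radius. Then $\rho\to0$, since the limit has no curvature. For a small $\gamma>0$, put
$$\sigma(x)=\rho+\operatorname{dist}(x,\text{necks}),\qquad\kappa(s)=(\rho/s)^\gamma+s^\gamma .$$
The sum of $\kappa(s)$ over dyadic $s\in[\rho,1]$ is bounded. We write $\kappa$ for $\kappa(\sigma)$.

Given great spheres $S_1,S_2$ with normals $n_1,n_2$, write $x=(x',x'')$ so that $\Gamma=S_1\cap S_2=\{x'=0\}$. Let $\theta$ be the angle of $x''$, and let $\Gamma(\theta)$ parametrise $\Gamma$. The level sets of $\theta$ are the *pages*.

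For a neck $q$, let $\mathcal C(q)=\{x\in\Sigma:|x-q|\le C_0\sigma(x)\}$, with $C_0$ large.

**Proposition 5.1.** *There are great spheres $S_1,S_2$ such that the following hold.*

1. *Every neck has radius $\approx\rho$, and every page passes within $C\rho$ of a neck. Rescaled by $\rho$ about any neck, $\Sigma$ converges smoothly to a translate of $\lambda\mathsf S_\alpha$, with $\lambda\approx1$ and wings parallel to the spheres.*
2. *$\{\sigma\ge C\rho\}$ consists of four wings, which are graphs over the four hemispheres. On a wing near $S_j$, and in $\mathcal C(q)$,*
$$|\nu\mp n_j|\le C\sqrt{\rho/\sigma}\,\kappa,\qquad|(x-q)\cdot n_j|\le C\sqrt{\rho\sigma}\,\kappa,\qquad|A|\le C\sqrt\rho\,\sigma^{-3/2}.$$
*Necks satisfy $|q'|\le C\sqrt\rho$ and $|q'-\tilde q'|\le C\sqrt{\rho l}\,\kappa(l)$, where $l=\rho+|q-\tilde q|$.*
3. *$\int H^2\le C\rho$ and $|H|\le C\sqrt\rho/\sigma$.*
4. *The heights $x\cdot n_j/\sqrt\rho$ converge to continuous functions $\hat u_j$ on $S_j$. If $H=o(\sqrt\rho)$ away from $\Gamma$, the spheres can be chosen so that $\hat u_j=0$.*

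*Proof.* About any neck, at any scale $l\ge C\rho$, $\Sigma$ is close to a transverse pair. Since $\Sigma$ is embedded, there are necks near every point of that pair's axis. So points of $\mathcal C(q)$ with $\sigma\gg\rho$ lie at a definite angle from the axis.

At such points, Lemmas 4.5 and 4.6 apply with $U\le C\rho/l$ and $K^{-1/5}\le C\kappa(l)$. The pairs $\mathbf C'$ at consecutive scales differ by $C\sqrt{\rho/l}\,\kappa(l)$. The pairs at unit scale for different necks differ by $C\sqrt\rho$, as they approximate the same wings. Summing gives (2), and the assertion on pages.

Two necks at nearly a right angle span a plane on which $\mathcal N(v)\le C\rho|v|^2$. So in general $\mathcal N(v)\le C\rho|v|^2+C|v'|^2$, and (2) gives $\mathcal N(q-\tilde q)\le C\rho l$.

Since $\mathcal N(q)\approx\rho(q)$, all necks along an arc of fixed length about a largest one have radius $\approx\rho$. Each contributes $c\rho^2(|v|^2-(v\cdot q)^2)$ to $\mathcal N(v)$, up to lower order, because the normals of a Scherk surface span $\mathbb R^3$. Summing along the arc gives $\mathcal N(v)\ge c\rho|v|^2$ for all $v$. Hence every neck has radius at least $c\rho$, proving (1).

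Part (3) follows from $\delta_0\le U(0)$ and interior estimates.

The convergence in (4) follows from (2). Join opposite wings by interpolation. The resulting graphs have gradient $O(\sqrt{\rho/\sigma})$ and differ from $\Sigma$ in area $O(\rho)$. Now expand the first variation along a smooth field $Z$ about the spheres. The quadratic terms are $O(\rho\log(1/\rho))$, and the term with $H$ is $o(\sqrt\rho)$. So
$$\sum_j\int_{S_j}\hat u_j\,(\Delta+2)(Z\cdot n_j)=0 .$$
The two functions $Z\cdot n_j$ are arbitrary. Hence each $\hat u_j$ is linear, and is removed by rotating $S_j$. ∎

## 6. Classification of Jacobi Fields

Let $f$ be a Jacobi field on $\mathsf S_\alpha$ with polynomial growth. Write $\{f,\nu_3\}$ for the flux of $f\nabla\nu_3-\nu_3\nabla f$ across a plane $x_3=\text{const}$. It does not depend on the plane.

By symmetry $\{\nu_i,\nu_3\}=0$. On the other hand,
$$\{x\cdot\nu,\nu_3\}\ne0.\tag{6.1}$$
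Indeed, the slice $x_3=\pi$ consists of the curves $x_2=\pm\varphi(x_1)$, with $\varphi$ even and strictly convex. By (1.3), $\varphi-x_1\varphi'$ decreases to $d(\alpha)/\cos\alpha\ge0$. So on this slice $\nu_3=0$, while $x\cdot\nu$ and $\partial_3\nu_3$ each have a sign.

The next proof uses a cell decomposition in the manner of Montiel–Ros [MR91].

**Lemma 6.1.** *Suppose $|f-\beta(x_3)\nu_3|\le C(1+|x|)^{1/2}$, with $\beta$ Lipschitz. Then $f$ is a linear combination of $\nu_1,\nu_2,\nu_3$ and $x\cdot\nu$.*

*Proof.* Subtracting a multiple of $x\cdot\nu$, we may assume $\{f,\nu_3\}=0$. Decompose $f$ under the reflections in $x_1$ and $x_2$.

If $f$ is odd in $x_1$, put $\phi=f/\nu_1$ and $w=\nu_1^2$ on $\{x_1>0\}$. Then $\operatorname{div}(w\nabla\phi)=0$, and so
$$\int_{B_R}w|\nabla\phi|^2\le CR^{-2}\int_{B_{4R}}w\phi^2+O(e^{-cR}).\tag{6.2}$$
The case where $f$ is odd in $x_2$ is the same.

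If $f$ is even in both variables, work on $\{x_1,x_2>0\}$ and put $w=1$. The planes $x_3=j\pi$ cut this region into cells $Q_j$ along curves $\gamma_j$, on which $\nu_3=0$. The Gauss map takes each cell conformally onto an octant, whose first two Neumann eigenvalues are $0$ and $6$. Hence
$$\int_{Q_j}|\nabla\psi|^2\ge3\int_{Q_j}|A|^2\psi^2\quad\text{whenever}\quad\int_{Q_j}|A|^2\psi=0 .$$

On $Q_j$ put $\phi=f-b_j\nu_3$, with $b_j$ chosen so that $\int_{Q_j}|A|^2\phi=0$. Then $\phi$ is continuous and $O((1+|x|)^{1/2})$. Test the Jacobi equation with $\phi\chi^2$, where $\chi=\chi_0(x_3/R)\chi_0(r/R)$.

The interface terms are $(b_j-b_{j-1})\int_{\gamma_j}\phi\chi^2\partial_3\nu_3$. They are exponentially small, since $\int_{\gamma_j}\phi\,\partial_3\nu_3=\pm\frac14\{f,\nu_3\}=0$. The squared $|A|^2$-mean of $\phi\chi$ on $Q_j$ is at most $CR^{-2}\int_{Q_j\cap B_{4R}}\phi^2$, up to exponentially small terms. So the spectral gap gives (6.2) again.

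In each case, (6.2) gives $\int_{B_R}w|\nabla\phi|^2\le CR$. Let $\phi_1$ be the difference between $\phi$ and its translate by one period. The Poincaré inequality gives $\int_{B_R}w\phi_1^2\le CR$. Since (6.2) also holds for $\phi_1$, it follows that $\phi_1=0$.

Thus $\phi$ is periodic and sublinear. On the cylindrical ends it is harmonic up to exponentially small terms, so it is bounded. Then (6.2) shows that it is constant. In the even case this gives $\phi=0$, and the smoothness of $f$ forces all $b_j$ to agree. ∎

## 7. Vanishing of the Mean Curvature

We now prove Theorem C. Suppose $H\not\equiv0$ along the sequence.

The components $Y_v=\nu\cdot v+H\,x\cdot v$, $v\in\mathbb R^4$, of the conformal Gauss map [Bry84] satisfy $LY_v=0$. For solutions $f,\tilde f$ of this equation, let $\{f,\tilde f\}$ be the flux of $f\nabla\tilde f-\tilde f\nabla f$ across a page. It does not depend on the page.

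By interior estimates, the part of the page through $q$ on which $\sigma\approx s$ contributes at most $C\sup|f|\sup|\tilde f|$. The suprema are over $\mathcal C(q)\cap\{\sigma\approx s\}$. By Proposition 5.1,
$$|Y_q-H|\le C\sqrt{\rho\sigma}\,\kappa\quad\text{on }\mathcal C(q).\tag{7.1}$$

For a neck $q$, let $Y_B$, with $B=B(q)\perp q$, be the best approximation to $H$ in $L^2(\Sigma\cap B_\rho(q))$. Put $H_q=H-Y_B$, and define
$$\mathsf m=\sup|H|\sqrt{\sigma/\rho},\qquad\mathsf M=\sup_q\sup_{\mathcal C(q)}\frac{|H_q|}{\sqrt{\rho\sigma}},\qquad\mathsf N=\mathsf M+\mathsf m+\mathsf m^2 .$$
Then $\mathsf m\le C\rho^{-1/2}$ and $|B|\le C\mathsf m$. Moreover,
$$H=\nu\cdot B+O(\mathsf N\sqrt{\rho\sigma})\quad\text{on }\mathcal C(q).\tag{7.2}$$

We compare (7.2) first on adjacent necks, and then on the wings at distance $l$. For necks $q,\tilde q$ with $l=\rho+|q-\tilde q|$, and for any $s\in[\rho,1]$, this gives
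$$\begin{gathered}|B-\tilde B|\le C\mathsf Nl,\qquad|B'-\tilde B'|\le C\mathsf N\sqrt{\rho l},\\ |B'|\le C\mathsf N\sqrt{\rho s}+C\mathsf m\sqrt{\rho/s}.\end{gathered}\tag{7.3}$$

Given $q$, let $q_\pm$ be necks with $\theta(q_\pm)=\theta(q)\pm\pi/2+O(\rho)$.

**Step 1: A transmission condition.** Let $l\gg\rho$ satisfy $l(1+\mathsf m)\le C$. Take a stereographic chart in which $\Gamma$ is parallel to the $x_3$-axis, centre it at a neck, and rescale by $l$. Write $\bar\rho=\rho/l$ and $\bar\sigma=\sigma/l$.

Suppose $Lf=0$ and $|f|\le C\bar\sigma^{-1/2}$ locally. On wings where $\nu\to\pm n_j$, the function $\pm f$ converges to a harmonic function $\hat f_j$ on the $j$th plane minus the axis. We claim that *the even part of $\hat f_j$ is harmonic across the axis* in either of two cases:

- $l\to0$;
- $l=1$, and at each neck $\sqrt\rho f$ and $H$ converge to multiples of $\nu_3$.

The Euclidean mean curvature $H_E$ is a combination of $H$ and some $Y_v$ with $v\in\Gamma$. So $|H_E|\le C\sqrt{\bar\rho/\bar\sigma}$.

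Let $e\perp e_3$, and let $\chi$ be compactly supported and rotationally symmetric about the axis. Put $\Phi=\chi e-(x\cdot e)\nabla\chi$ and $\phi=\nu\cdot\Phi+H_E\,\chi\,x\cdot e$. The symmetric part of $\nabla\Phi$ is $-(x\cdot e)\nabla^2\chi$. Hence
$$L\phi=\nu\cdot\operatorname{tr}_\Sigma\nabla^2\Phi+2(x\cdot e)\big(A:\nabla^2\chi+2\nabla H_E\cdot\nabla\chi\big)+O(|H_E|+H_E^2).$$

We pass to the limit in $\int fL\phi=0$. The last term contributes $o(1)$. For the middle term we have
$$|A|+|\nabla H_E|\le C\sqrt{\bar\rho}\,\bar\sigma^{-3/2},\qquad|x\cdot e|\le C\bar\sigma+C\sqrt{\bar\rho}\,\kappa(l).$$
So it contributes $O(\kappa(l))+o(1)$, which tends to zero if $l\to0$.

If $l=1$, the region $\sigma\ge R\rho$ contributes $O(1/R)+o(1)$ to this term. In the remaining region, $x\cdot e/\sqrt\rho$ is nearly constant on each period. The tensors $\nu_3A$ and $\nu_3\nabla\nu_3$ are odd under the symmetry $x\mapsto-x$ of $\mathsf S_\alpha$, so their integrals over a period vanish.

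We conclude that $\sum_j(e\cdot n_j)\int\hat f_j\Delta\chi=0$ for all $e$ and $\chi$. This proves the claim.

**Step 2: $\mathsf M\le C(\mathsf m+\mathsf m^2)$.** Suppose not. Choose $l_0$ with $\rho+\mathsf m/\mathsf M\ll l_0\ll1/(1+\mathsf m)$. By (7.3), $|B'|\le C\mathsf M\sqrt{\rho l_0}$. Hence
$$H_q=o(\mathsf M\sqrt{\rho\sigma})\quad\text{on }\mathcal C(q)\cap\{\sigma\gg l_0\}.\tag{7.4}$$
So $\mathsf M$ is nearly attained at some $(q,x)$ with $l=\sigma(x)\le Cl_0$. Put $f=H_q/(\mathsf M\sqrt{\rho l})$ and rescale by $l$. Near another neck $\tilde q$ we use $H_q=H_{\tilde q}+Y_{\tilde B-B}$.

*Suppose $l/\rho\to\infty$.* By (7.3), Step 1 applies, and $\hat f_j=\beta(x_3)\cdot n_j+O(r^{1/2})$. Here $r$ is the distance to the axis, and $\beta$ is $\frac12$-Hölder with $\beta(0)=0$.

The odd part of $\hat f_j$ vanishes on the axis, so it is harmonic across the axis too. Thus $\hat f_j$ is entire and $O(|x|^{1/2})$, and therefore zero. This contradicts the choice of $x$.

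*Suppose $l\approx\rho$.* Then $f$ converges to a non-zero Jacobi field $f_\infty$ on a Scherk surface. It is orthogonal to the $\nu_i$ on a ball, and by (7.3) it satisfies the hypothesis of Lemma 6.1.

On $\mathcal C(q_\pm)$ we have $|H_q|\le C|B'|+C(\mathsf m+\mathsf m^2)\sqrt{\rho/\sigma}$. Evaluating on the pages through $q_\pm$ and using (7.1), we get $\{H_q,Y_{q_\pm}-H\}=o(\mathsf M\rho)$. Hence $\{H_q,Y_v\}=o(\mathsf M\rho)$ for $v=q_+-q_-$.

Now evaluate this flux on the page through $q$. There $|Y_v|\le C\sqrt{\rho/\sigma}\,\kappa$, and $Y_v\to2\nu_3$ at the neck. By (7.4), the region $\sigma\ge R\rho$ contributes $(O(R^{-\gamma})+o(1))\mathsf M\rho$. So $\{f_\infty,\nu_3\}=0$. Lemma 6.1 and (6.1) give $f_\infty=0$, a contradiction.

**Step 3: $\mathsf m\le C$.** Suppose $\mathsf m\to\infty$, so that $\mathsf N\le C\mathsf m^2$. By Proposition 5.1(3), $\mathsf m$ is attained where $\sigma\le C\mathsf m^{-2}$. Then (7.2), and (7.3) with $s=1/\mathsf m$, give $|B|\ge c\mathsf m$ at the nearest neck.

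By (7.3), this persists along an arc of length $c/\mathsf m$. So $\int H^2\ge c\mathsf m\rho$, contradicting Proposition 5.1(3).

Consequently $\mathsf N\le C\mathsf m$ and $B=\mathsf m\,b\,\dot\Gamma(\theta)+O(\mathsf m\sqrt\rho)$. Here $b$ converges uniformly to a Lipschitz function of $\theta$. At each neck, $H/\mathsf m\to b\nu_3$.

**Step 4: The wings.** Apply Step 1 with $l=1$ and $f=H/(\mathsf m\sqrt\rho)$. By (7.2),
$$\hat f_j=\beta(\theta)\cdot n_j-b\,\partial_\theta\hat u_j+O(r^{1/2}),$$
where $\beta=\lim B'/(\mathsf m\sqrt\rho)$.

Since $\hat u_j$ is continuous and $b$ is Lipschitz, the odd part of $\hat f_j$ has zero distributional trace on $\Gamma$. It therefore vanishes. So $\hat f_j$ is harmonic on all of $S_j$, and equals a constant $c_j$.

The balancing condition $\int H\nu=0$ gives $c_1n_1+c_2n_2=0$. Therefore
$$H=o(\mathsf m\sqrt\rho)\quad\text{away from }\Gamma.\tag{7.5}$$
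By Proposition 5.1(4), we may now assume that all necks have $q'=o(\sqrt\rho)$.

**Step 5: The axis.** Define $\mathbf c\in\mathbb R^4$ by $\mathbf c\cdot v=\{H,Y_v\}$. We can write
$$H=H_q+\tfrac12\mathsf mb\,\big((Y_{q_+}-H)-(Y_{q_-}-H)\big)+Y_{B_1},\qquad|B_1|\le C\mathsf m\sqrt\rho .$$
Pair each term with $Y_v$ on its own page. For the last term we use that $|Y_v|$, and the integral of $|\nabla Y_v|$ over a page, are at most $C|v|$. This gives $|\mathbf c|\le C\mathsf m\sqrt\rho$. So $\mathbf c\cdot q=\mathbf c''\cdot q''+o(\mathsf m\rho)$ for every neck $q$.

Next evaluate $\mathbf c\cdot q=\{H,Y_q-H\}$ on the page through $q$. At the neck, $(Y_q-H)/\rho$ converges to $-x\cdot\nu$ plus a translation field. The wings are negligible by (7.1) and (7.5). So (6.1) gives $\mathbf c\cdot q=\mathsf m\rho\,(c_*\lambda b+o(1))$, where $c_*\ne0$ and $\lambda$ is the local scale from Proposition 5.1(1).

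Hence $\lambda b\to\mathbf c_\infty\cdot\Gamma(\theta)$ uniformly, for some $\mathbf c_\infty$ in the plane of $\Gamma$.

Finally, divide $\int H\nu''=0$ by $\mathsf m\rho$. The wings are again negligible, and we obtain $\int\lambda b\,\dot\Gamma\,d\theta\to0$. So $\mathbf c_\infty=0$ and $b=0$.

Now (7.2) and (7.5) give $|H|=o(\mathsf m)\sqrt{\rho/\sigma}$ everywhere. This contradicts the definition of $\mathsf m$, and proves Theorem C. ∎

## 8. Symmetry and Conclusion

It remains to prove Theorem D. Now $\Sigma$ is minimal, and we choose the spheres so that $\hat u_j=0$.

### 8.1. Two reflection symmetries

We use an integral form of Alexandrov reflection (cf. [Sch83]).

For two distinct great spheres, the poles of two adjacent hemispheres form a non-degenerate critical pair for the distance. So some geodesic meets two adjacent wings orthogonally, near the poles. Let $\Pi$ be the great sphere which perpendicularly bisects this segment.

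Remove the poles of $\Pi$ and write the metric as $\operatorname{sech}^2\!y\,(g_\Pi+dy^2)$. A Scherk surface projects two-to-one onto the complement of disjoint convex discs in its symmetry plane, with non-degenerate folds. By Proposition 5.1, $\Sigma$ therefore consists of two graphs $y_1\le y_2$ over a domain $\mathcal D\subset\Pi$.

Put $J_i=(1+|\nabla y_i|^2)^{1/2}$. Then $J_i^2\le C(1+\rho/d)$, where $d=\operatorname{dist}(\cdot,\partial\mathcal D)$. The function $w=y_1+y_2$ is smooth up to $\partial\mathcal D$. By construction, $w$ and $\nabla w$ vanish at the foot of the geodesic.

Each graph solves $\operatorname{div}(\nabla y_i/J_i)=-2\tanh y_i/J_i$, and their boundary fluxes cancel. Hence
$$\int_{\mathcal D}\Big(\frac{\nabla y_1}{J_1}+\frac{\nabla y_2}{J_2}\Big)\cdot\nabla\phi=2\int_{\mathcal D}\Big(\frac{\tanh y_1}{J_1}+\frac{\tanh y_2}{J_2}\Big)\phi.\tag{8.1}$$

Let $N_1,N_2$ be the upward normals of the graphs of $-y_1$ and $y_2$, in the product metric. The bracket on the right is at most $|w|+|N_1-N_2|$. Taking $\phi=w$ gives
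$$\int\min(1,d/\rho)^{3/2}|\nabla w|^2\le C\int(J_1+J_2)|N_1-N_2|^2\le C\int w^2 .$$

Suppose $w\not\equiv0$. The Poincaré inequality with weight $d^{3/2}$ holds uniformly on the connected pieces of $\mathcal D$ of size $C\rho$ along the necks. Interpolating the averages over these pieces, we find that $w/\|w\|_{L^2}$ converges in $L^2$ to a non-zero function $\hat w\in H^1(\Pi)$.

The neck region has small measure, so by Cauchy–Schwarz it contributes nothing to the limit of (8.1). The linearised equation is unchanged under $y\mapsto-y$. So $\hat w$ is a Jacobi field on a whole great sphere, written as a graph over $\Pi$. It vanishes to first order at one point, and therefore is zero. This contradiction shows that $\Sigma$ is symmetric in $\Pi$.

The other bisector gives a second mirror. The product of the two reflections is a rotation through $\pi+o(1)$. This angle is exactly $\pi$, since otherwise its powers would make the limit rotationally symmetric.

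We may therefore take the mirrors to be $x_1=0$ and $x_2=0$, and take $S_1\cup S_2$ symmetric in them.

### 8.2. The angle and the period

Let $r=\operatorname{dist}(\cdot,\Gamma)$ and $\varrho=\sin r$, and let $\vartheta$ be the angle of $x'$. The wing in the first quadrant is the graph of a function $\vartheta$ over $\{r\ge C\rho\}$ in a hemisphere. It satisfies
$$\operatorname{div}(\varrho^2\nabla\vartheta/J)=0,\qquad J=(1+\varrho^2|\nabla\vartheta|^2)^{1/2}.\tag{8.2}$$
So the flux in (8.2) across $\{r=R\rho\}$ vanishes. If $\alpha<\pi/4$, then (1.3) gives $\partial_r\vartheta<0$ on this circle for large $R$. Hence $\alpha=\pi/4$.

The flux $\mathcal F$ of the Killing field $\partial_\theta$ across a page does not depend on the page. On a wing its density is $\cos r\,(1+\varrho^2\vartheta_r^2)/J$, which is $\cos r\,(1+O(\varrho^2|\nabla\vartheta|^2))$. By Proposition 5.1(2) and (4),
$$\mathcal F-4=\rho\,(\lambda\ell_0+o(1)).$$
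Here $\ell_0$ is the limit as $R\to\infty$ of the length of $\mathsf S_{\pi/4}\cap\{x_3=0,\ r<R\}$ minus $4R$. This slice consists of two convex curves asymptotic to the diagonals, so $\ell_0<0$. Thus $\lambda$ is asymptotically constant along $\Gamma$.

It follows that $\Sigma$ meets $\Gamma$ transversally at $2N$ points $\theta_j$, with spacing $(1+o(1))\pi/N$. We redefine $\rho=1/N$, so that $\lambda\to1$.

### 8.3. Comparison with the Lawson surface

Let $\xi=\xi_{N-1,1}$. It is minimal, hence balanced, and by (0.1) everything above applies to it.

By its construction [Law70], we can position $\xi$ so that it has the same mirrors as $\Sigma$ and meets $\Gamma$ exactly at $\theta=j\pi/N$. Its wing function $\vartheta_\xi$ equals $\pi/4$ on the meridians through these points. By (8.2), $\vartheta_\xi-\pi/4$ and its $\rho$-scaled derivatives are $O(e^{-cr/\rho})$.

Arrange that $\theta_0=0$, and that the two surfaces have the same rescaled limit there. Put $\phi_j=\theta_j-j\pi/N$, and let $\xi_j$ be $\xi$ rotated along $\Gamma$ by $\phi_j$. Near $\Gamma(\theta_j)$, the surface $\Sigma$ is the normal graph over $\xi_j$ of a function $f_j$ which vanishes at that point. For a large fixed $R_0$, put
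$$m=\rho^{-1}\max_j\ \sup_{B_{3R_0\rho}(\Gamma(\theta_j))}|f_j|.$$
Then $m\to0$ and $|\phi_{j+1}-\phi_j|\le Cm\rho$. If $m=0$, then $\Sigma=\xi_0$ by unique continuation. So suppose $m>0$.

**Step 1: The wing.** Interpolate the $\phi_j$ by a smooth function $\phi(\theta)$ with $|\phi^{(i)}|\le Cm\rho^{1-i}$ for $i\ge1$. Let $\chi(r)$ equal $1$ near $\Gamma$ and $0$ near the pole. Put
$$w=\vartheta-\vartheta_\xi(r,\theta-\chi(r)\phi(\theta)).$$
On $\{r\ge R_0\rho\}$, (8.2) gives
$$\operatorname{div}(\varrho^2\mathbf a\nabla w)=O(me^{-cr/\rho}),\tag{8.3}$$
where $\mathbf a$ is close to the identity in the scale-invariant $C^1$ norm. Near the boundary, $|w|+\rho|\nabla w|\le Cm$.

The energy estimate and Hardy's inequality give $\int\varrho^2|\nabla w|^2\le Cm^2\rho$. So there is a constant $w_0=O(m)$ with $|w-w_0|\le Cm\sqrt\rho$ on $\{r\ge r_0\}$. For small fixed $r_0$, the function $r^{-3/4}$ is a strict supersolution on $\{R_0\rho\le r\le r_0\}$. Hence
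$$|w-w_0|+\varrho|\nabla w|\le Cm\big((\rho/r)^{3/4}+\sqrt\rho\big).\tag{8.4}$$

**Step 2: The blow-up.** For any choice of indices $j$, $f_j/(m\rho)$ converges to a Jacobi field $f$ on $\mathsf S_{\pi/4}$ which is even in $x_1$ and $x_2$. Place the origin at the limit of $\Gamma(\theta_j)$, where $f$ vanishes.

Let $f_\alpha$ be the Jacobi field obtained by varying $\alpha$, adjusted by a multiple of $\nu_3$ so that it vanishes at the origin. Since $d'(\pi/4)=-2$, it equals $r-2$ on the wing, up to exponentially small terms.

Put $c_\infty=\lim w_0/m$. By (8.4), Lemma 6.1 applies to $f-c_\infty f_\alpha$. Therefore
$$f=c_\infty f_\alpha+e_j\,x\cdot\nu .$$

**Step 3: The angle coefficient.** By (8.3), the flux of $\varrho^2\mathbf a\nabla w$ across $\{r=R\rho\}$ is $O(m\rho e^{-cR})$. Near every $\theta_j$, the limit of $w/m$ is $c_\infty(1-2/r)$ up to exponentially small terms. So this flux, divided by $m\rho$, tends to $4\pi c_\infty+O(e^{-cR})$. Letting $R\to\infty$ gives $c_\infty=0$.

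**Step 4: The dilation coefficient.** Compare the fluxes $\mathcal F$ of $\Sigma$ and $\xi_j$ on a page near $\theta_j$. The region $r\le R\rho$ contributes $m\rho\,(\ell_0e_j+O(e^{-cR})+o(1))$ to the difference. By (8.4), the wings contribute $O(m^2\rho+m\rho e^{-cR})$. Hence
$$\mathcal F(\Sigma)-\mathcal F(\xi)=m\rho\,(\ell_0e_j+o(1)).$$
The left side does not depend on $j$, so in the limit neither does $e_j$.

On the other hand, $\phi_{j+1}-\phi_j=\pi m\rho\,(e_j+o(1))$, and these differences sum to zero around $\Gamma$. Hence $e_j=0$.

So $f=0$ for every choice of $j$, which contradicts the definition of $m$. Thus $\Sigma$ is congruent to $\xi_{N-1,1}$, and $N-1$ is its genus. This proves Theorem D, and with it Theorem A. ∎
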